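\documentclass[12pt]{article}
\usepackage[margin=1in, a4paper]{geometry}
\usepackage{amsmath,enumerate,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\def\RR{{\mathbb R}}
\def\Sn{{\mathbb S}^n}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cD{{\mathcal D}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Generic compactness for the Nirenberg problem\\ holds exactly up to dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the dimensions in which the Nirenberg problem on $\Sn$ has a compact solution set for a generic positive prescribed scalar curvature. Generic compactness was known for $n\le5$. We prove it for $n=6$ and disprove it for every $n\ge7$. In the latter dimensions there is a set of functions, open in $C^2$ and dense in $C^{1,\beta}$ for every $\beta<1$, each of which is the scalar curvature of infinitely many conformal metrics with unbounded volume. We also show that, for $n\geq7$, generic $k$ and small $\eps>0$, the problem with curvature $1+\eps k$ has either no solution or infinitely many, and we decide which alternative holds. The solutions are bubble towers of arbitrary heights, and no symmetry is assumed.
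\end{abstract}

\section{Introduction}

Let $(\Sn,g_0)$ be the round sphere. The Nirenberg problem asks which functions are scalar curvatures of metrics conformal to $g_0$. For $n\ge3$ put
\[
m=\frac{n-2}2,\qquad p=\frac{n+2}{n-2},\qquad c_n=\frac{n(n-2)}4 .
\]
The metric $u^{4/(n-2)}g_0$ has scalar curvature $n(n-1)K$ precisely when
\begin{equation}\label{main}
\cL u:=-c_n^{-1}\Delta_{g_0}u+u=Ku^p,\qquad u>0\quad\text{on }\Sn .
\end{equation}
We consider positive $K$, and we call $\int_{\Sn}u^{p+1}$ the volume of $u$.

Kazdan and Warner \cite{KW} found obstructions to solvability. Sufficient conditions without symmetry were given by Chang and Yang \cite{CY1} for $n=2$ and by Bahri and Coron \cite{BC} for $n=3$. The degree theory of the problem rests on the fact that the set of all solutions is compact for an open and dense set of $K$. For $n=2,3$ this is due to Han \cite{H}, Chang, Gursky and Yang \cite{CGY} and Schoen and Zhang \cite{SZ}, and for $n=4$ to Li \cite{L96}. In higher dimensions the compactness theorems of Li \cite{L95,L96} and of Chen and Lin \cite{CL98,CL01} require $K$ to be flat at its critical points, at least to an order greater than $(n-2)/2$. Morse functions meet this requirement when $n=5$, but not when $n\ge6$.

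Blow-up is known to occur along certain hypersurfaces of curvature functions \cite{L96}. For axisymmetric $K$ with flatness order $n-2$ at the poles, Li, Nguyen and Wang \cite{LNW} recently determined the side of the hypersurface from which it occurs. There are also individual functions $K$ with infinitely many solutions. Chen and Lin \cite{CL99} found axisymmetric examples with unbounded volume for $n\ge7$, and other examples are due to Yan \cite{Y}, Wei and Yan \cite{WY} and Leung \cite{Le}. In these examples $K$ has infinitely many critical points, so they leave the generic case open. For Morse functions, Malchiodi and Mayer \cite{MM1,MM2} analyzed subcritical blow-up with bounded energy and proved existence and non-existence theorems. Ahmedou, Ben Ayed and El Mehdi \cite{ABE} obtained $N$ solutions for $n\ge7$ when $K$ has at least two critical points with negative Laplacian, all solutions are non-degenerate, and $\max K/\min K<1+\eps_N$. Their $\eps_N$ tends to zero as $N\to\infty$, so they obtain finitely many solutions for any fixed $K$.

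In this paper we decide, in all remaining dimensions, whether compactness is generic. The corresponding question for the Yamabe problem concerns all conformal classes other than the round one, and there the last compact dimension is $24$ \cite{KMS,Br,BM}. For generic curvature functions on the sphere it turns out to be $6$.

We need some notation. Let $C^\ell_+$ be the set of positive functions in $C^\ell(\Sn)$. Following \cite{LNW}, but without symmetry, let $\Lambda(K)$ be the supremum of $\|u\|_{L^\infty}$ over all solutions of \eqref{main}, with $\Lambda(K)=0$ if there are none. Let $\pi:\Sn\to\RR^n\cup\{\infty\}$ be a stereographic projection, so that after a rotation $\pi^{-1}(y)=(2y,1-|y|^2)/(1+|y|^2)$. The \emph{bubbles} are the functions
\[
U_{x,\mu}(y)=\Big(\frac{2\mu}{\mu^2+|y-x|^2}\Big)^m,\qquad x\in\RR^n,\ \mu>0,
\]
and we put $U=U_{0,1}$. In formulas on $\RR^n$ we write $K$ for $K\circ\pi^{-1}$ and $u$ for $U\cdot(u\circ\pi^{-1})$. Then \eqref{main} becomes $-\Delta u=c_nKu^p$, and the bubbles are its solutions for $K\equiv1$. The other objects in our statements are the following.

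\medskip
\begin{center}
\begin{tabular}{l|p{0.78\textwidth}}
Symbol & Definition\\
\hline
$\cM$ & The Morse functions $k\in C^2(\Sn)$ with $\Delta_{g_0}k\ne0$ at every critical point\\
$\cP(k)$ & The non-degenerate critical points of $k$ at which $\Delta_{g_0}k<0$\\
$\Gamma_k$ & The function $\Gamma_k(x,\mu)=\int_{\RR^n}k\,U_{x,\mu}^{p+1}\,dy$ on the manifold of bubbles
\end{tabular}
\end{center}
\medskip

\noindent The set $\cM$ is open and dense. For $k\in\cM$ the set $\cP(k)$ is finite and contains the maximum points of $k$. The function $\Gamma_k$ integrates $k$ against the round metrics conformal to $g_0$, so it does not depend on the choice of $\pi$.

Our main result is the following.

\begin{thm}\label{T1}
\begin{enumerate}[(a)]
\item Let $n\in\{5,6\}$. There is an open set $\mathcal G\subset C^2_+$, with $\mathcal G\cap C^\ell$ dense in $C^\ell_+$ for every $2\le\ell\le\infty$, such that $\Lambda$ is locally bounded on $\mathcal G$ and \eqref{main} has finitely many solutions for each $K\in\mathcal G$.
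\item Let $n\ge7$. There is an open set $\mathcal U\subset C^2_+$, dense in $C^2_+$ for the $C^{1,\beta}$ norm for every $\beta<1$, such that for each $K\in\mathcal U$ equation \eqref{main} has a sequence of solutions whose volumes tend to infinity. In particular $\Lambda\equiv\infty$ on $\mathcal U$.
\end{enumerate}
\end{thm}

The five-dimensional estimate is due to Chen and Lin, and is included because it costs only a few lines. For $n=6$ we show that blow-up near $K\in\cM$ requires a solution whose metric $g$ satisfies $\Delta_gR_g+2R_g^2=0$ at a critical point of its scalar curvature $R_g$; see Proposition \ref{low}.

Near the constants we can say when solutions exist.

\begin{thm}\label{T2}
Let $n\ge7$ and $k\in\cM$. There is $\eps_0>0$ such that the following holds for $K=1+\eps k'$ whenever $0<\eps<\eps_0$ and $\|k'-k\|_{C^2}<\eps_0$.
\begin{enumerate}[(a)]
\item If $\cP(k)$ has at least two points, or if $\Gamma_k$ has a non-degenerate critical point, then \eqref{main} has infinitely many solutions, with unbounded volumes.
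\item If $\cP(k)$ has exactly one point and $\Gamma_k$ has no critical point, then \eqref{main} has no solution.
\end{enumerate}
Consequently, for $k$ in an open dense subset of $C^2(\Sn)$, equation \eqref{main} with $K=1+\eps k$ has either no solution for all small $\eps>0$, or infinitely many solutions for all small $\eps>0$.
\end{thm}

Under the hypotheses of (a), the existence of one solution was known; see \cite{CY2,AGP,CNY,MM2}. Part (b) applies to $k=x^{n+1}$, so the density in Theorem \ref{T1}(b) cannot be improved to density in $C^2$.

Both multiplicity statements come from the next theorem. Its essential feature is that $\eps_0$ does not depend on the heights $N_a$.

\begin{thm}\label{T3}
Let $n\ge7$ and $k\in C^2(\Sn)$. Let $\bar P_1,\dots,\bar P_s\in\cP(k)$ be distinct points of an open set $V\subset\Sn$, and use stereographic coordinates in which they are finite. Assume that
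\begin{enumerate}[(I)]
\item $s\ge2$, or
\item $s\ge1$, $V=\Sn$, and $\Gamma_k$ has a non-degenerate critical point.
\end{enumerate}
For every $\eta\in(0,\frac12)$ there is $\eps_0>0$ with the following property. Let $0<\eps\le\eps_0$, let $K\in C^2_+$ satisfy
\begin{equation}\label{hypK}
K\le2,\qquad \|\eps^{-1}(K-1)-k\|_{C^2(V)}\le\eps_0,
\end{equation}
and let $P_a$ be the critical point of $K$ near $\bar P_a$. Then for all positive integers $N_1,\dots,N_s$ there is a solution $u$ of \eqref{main} with $|u-W|\le\eta W$ on $\RR^n$, where
\[
W=\sum_{a=1}^s\sum_{j=1}^{N_a}U_{x_{a,j},\mu_{a,j}}+\begin{cases}0&\text{in case (I)},\\ U_{x_*,\mu_*}&\text{in case (II)}.\end{cases}
\]
Here $(x_*,\mu_*)$ is near the critical point of $\Gamma_k$, $|x_{a,j}-P_a|\le\mu_{a,j}$, and
\[
\mu_{a,1}\asymp\begin{cases}\eps^{1/(n-4)}&\text{in case (I)},\\ \eps^{2/(n-6)}&\text{in case (II)},\end{cases}
\qquad\quad \mu_{a,j}^{\,n-6}\asymp\eps^2\mu_{a,j-1}^{\,n-2}\quad(j\ge2),
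\]
with constants independent of $\eps$, $K$, $j$ and the $N_a$. If $W$ has $N$ terms, the volume of $u$ lies between $(1-\eta)N|\Sn|$ and $(1+\eta)N|\Sn|$.

Some of the $N_a$ may also be taken infinite. Then $u$ solves \eqref{main} away from the corresponding points $P_a$ and defines a complete metric there.
\end{thm}

Different heights give different solutions. So if $\cP(k)$ has $s\ge2$ points, then for one fixed small $\eps$ and every $N\ge2$ there are at least $\binom{N+s-1}{s-1}-s$ solutions made of $N$ bubbles.

The solutions with $s=2$ and $N_1=N_2=1$ in case (I) are of the type found by Cao, Noussair and Yan \cite{CNY}. The radial prototypes of our towers, finite and infinite, are those of Chen and Lin \cite{CL99,CL99b}, which were obtained by ODE methods. For Yamabe-type equations, positive towers were constructed in \cite{MPV,Pr}, with a perturbation parameter whose smallness depends on the height.

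Let us describe the proofs. The interactions in a tower decay doubly exponentially in $j$, so an estimate of the remainder in the energy norm cannot detect the upper bubbles. We instead give each bubble its own remainder, living on its own copy of $\Sn$. The resulting system is a small perturbation of an uncoupled one, in the supremum norm over the bubbles. This is in the spirit of Angenent's shadowing lemma \cite{An}. It gives $u=(1+o(1))W$ pointwise, which is enough to evaluate the Pohozaev identities on all necks. Using local Pohozaev identities as reduced equations is a known device; see for instance \cite{PWY}.

For the a priori estimates we reflect a solution in a single sphere, chosen so that a first Dirichlet eigenvalue vanishes. Convexity of $u^p$ then gives an identity with a sign. This use of convexity goes back to Pacella \cite{Pa}. It replaces the moving plane and moving sphere arguments by which estimates of this kind were first proved \cite{CL97,CL98,CL01,Z}. The special role of dimension six for blow-up with a non-zero weak limit is familiar from Yamabe-type equations \cite{Dr}.

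\section{Proofs}

Besides standard elliptic theory and the Brouwer degree, we use two results. The first is the theorem of Caffarelli, Gidas and Spruck \cite{CGS}: a non-negative $C^2$ solution of $-\Delta v=c_nv^p$ on $\RR^n$ is zero or a bubble. The second is the parametric form of the Sard--Smale theorem \cite{Sm}: if $0$ is a regular value of a smooth map $G(x,f)$ between open subsets of separable Banach spaces and $\partial_xG$ is Fredholm, then $0$ is a regular value of $G(\cdot,f)$ for a residual set of $f$.

We also fix a form of the Pohozaev identity. Let $\mathfrak X$ be the space of vector fields on $\RR^n$ spanned by $e_1,\dots,e_n$ and $y$. For $X\in\mathfrak X$ and a ball $B$ with outer normal $\nu$, put $\cD_Xu=X\cdot\nabla u+\frac mn(\Div X)u$ and
\begin{align*}
I_B(X)&=\int_B(X\cdot\nabla K)\,u^{p+1},\\
J_B(X)&=\int_{\partial B}\Big[\frac1{m^2}\big(|\nabla u|^2X\cdot\nu-2\,\partial_\nu u\,\cD_Xu\big)-Ku^{p+1}X\cdot\nu\Big].
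\end{align*}
We have $2\nabla u\cdot\nabla\cD_Xu=\Div(|\nabla u|^2X)$ and $(p+1)u^p\cD_Xu=\Div(u^{p+1}X)$. Hence, if $u>0$ belongs to $W^{2,2n}_{\rm loc}$ and $-\Delta u=c_n(Ku^p+E)$, then
\begin{equation}\label{poh}
I_B(X)+J_B(X)=(p+1)\int_BE\,\cD_Xu .
\end{equation}
If $u$ comes from a $C^1$ function on $\Sn$, then $u+|y||\nabla u|=O(|y|^{-2m})$ at infinity, and \eqref{poh} also holds for $B=\RR^n$ with $J_B=0$. We write $\mathbf X_{P,\mu}=(\mu e_1,\dots,\mu e_n,\,y-P)$, a basis of $\mathfrak X$, so that $I_B(\mathbf X_{P,\mu})$ and $J_B(\mathbf X_{P,\mu})$ lie in $\RR^n\times\RR$.

\subsection{A finite-dimensional reduction, uniform in the heights}\label{S1}

In this subsection and the next we are in the setting of Theorem \ref{T3}, with all $N_a$ finite. Note that $m>2$. The Euclidean Hessian $H_a=\nabla^2k(\bar P_a)$ is invertible and has negative trace. Fix $r_0\in(0,1)$ such that the closed balls $\bar B(\bar P_a,3r_0)$ are disjoint and contained in $V$. Fix $\xi_0\in(0,1]$ such that
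\[
b_a(\xi):=-\xi\cdot H_a\xi-\frac{\tr H_a}{n-2}>0\qquad\text{for }|\xi|\le\xi_0,\ 1\le a\le s .
\]

The bubbles are indexed by $\alpha=(a,j)$ with $1\le j\le N_a$, and in case (II) also by $\alpha=*$. The \emph{roots} are the indices $(a,1)$ in case (I) and the index $*$ in case (II). The other indices are called \emph{upper}. In case (II) put $\mu_{a,0}=1$. We define centers, scales and neck radii by $x_{a,j}=P_a+\mu_{a,j}\xi_{a,j}$ and
\begin{equation}\label{scales}
\begin{aligned}
\mu_{a,1}&=t_{a,1}\,\eps^{\frac1{2m-2}},& r_{a,1}&=r_0&&\text{if $(a,1)$ is a root},\\
\mu_{a,j}&=t_{a,j}\,(\eps\mu_{a,j-1}^m)^{\frac1{m-2}},\quad& r_{a,j}&=\sqrt{\mu_{a,j}\mu_{a,j-1}}\quad&&\text{if $(a,j)$ is upper}.
\end{aligned}
\end{equation}
Let $\omega=(t_{1,1},\dots,t_{s,1})$ in case (I) and $\omega=(x_*,\mu_*)$ in case (II). The parameters range over
\[
\Omega=\big\{\omega\in D,\quad |\xi_{a,j}|\le\xi_0\text{ for all }(a,j),\quad T^{-1}\le t_\alpha\le T\text{ for upper }\alpha\big\}.
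\]
Here $D$ is a compact subset of $(0,\infty)^s$, respectively of $\RR^n\times(0,\infty)$, and $T>1$. Both will be chosen in Subsection \ref{S2}, independently of $\eps$, $K$ and the heights.

Constants $C$ are independent of $\eps$, $K$, the heights, the index $\alpha$ and the point of $\Omega$. The symbol $o(1)$ denotes a quantity which tends to zero with $\eps_0$, uniformly in all of these. For example, $\mu_{a,j}/\mu_{a,j-1}\le T\eps^{1/(m-2)}=o(1)$ for upper indices.

Write $U_\alpha=U_{x_\alpha,\mu_\alpha}$ and $W=\sum_\alpha U_\alpha$. Let $B_{a,j}=B(P_a,r_{a,j})$, $B_{a,N_a+1}=\emptyset$ and $B_*=\RR^n$. We partition $\RR^n$ into the sets $A_{a,j}=B_{a,j}\setminus B_{a,j+1}$ and the exterior region $\RR^n\setminus\bigcup_aB_{a,1}$. In case (II) the exterior region is called $A_*$. In case (I) we add it to $A_{1,1}$.

The map $\Phi_\alpha(\theta)=x_\alpha+\mu_\alpha\pi(\theta)$, $\theta\in\Sn$, pulls the metric $U_\alpha^{2/m}|dy|^2$ back to $g_0$. On $\Sn$ define
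\[
\chi_\alpha=\mathbf 1_{A_\alpha}\circ\Phi_\alpha,\qquad K_\alpha=K\circ\Phi_\alpha,\qquad \rho_\alpha=\chi_\alpha\cdot\Big(\frac{W-U_\alpha}{U_\alpha}\circ\Phi_\alpha\Big).
\]
Put $q=2n$. By Lemma \ref{A1},
\begin{equation}\label{small}
0\le\rho_\alpha\le C,\qquad \|\rho_\alpha\|_{L^q}+\|1-\chi_\alpha\|_{L^q}+\|K_\alpha-1\|_{L^q}=o(1).
\end{equation}

\subsubsection{The linearized operator and the system}

The kernel of $\cL-p$ consists of the first spherical harmonics $c\cdot\theta$, $c\in\RR^{n+1}$. Let $Y=\{\psi\in W^{2,q}(\Sn):\int_{\Sn}\psi\,\theta=0\}$, which embeds in $C^1(\Sn)$. By the Fredholm alternative,
\[
\mathcal T:Y\times\RR^{n+1}\to L^q(\Sn),\qquad \mathcal T(\psi,c)=\cL\psi-p\psi-c\cdot\theta,
\]
is an isomorphism. This is the only linear operator we need to invert.

Consider families $(\psi,c)=(\psi_\alpha,c_\alpha)_\alpha$ in $Y\times\RR^{n+1}$, with the norm
\[
\|(\psi,c)\|=\max_\alpha\big(\|\psi_\alpha\|_{W^{2,q}}+|c_\alpha|\big).
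\]
To such a family we associate
\[
u=\sum_\alpha U_\alpha\,(1+\psi_\alpha\circ\Phi_\alpha^{-1}),\qquad w_\alpha=\frac u{U_\alpha}\circ\Phi_\alpha ,
\]
and we consider the system
\begin{equation}\label{system}
\cL(1+\psi_\alpha)=\chi_\alpha\,(K_\alpha w_\alpha^p+c_\alpha\cdot\theta)\quad\text{on }\Sn,\quad\text{for all }\alpha .
\end{equation}
By conformal covariance, $-\Delta(U_\alpha\,f\circ\Phi_\alpha^{-1})=c_nU_\alpha^p\,(\cL f)\circ\Phi_\alpha^{-1}$. Since the $A_\alpha$ partition $\RR^n$, summation over $\alpha$ shows that \eqref{system} implies
\begin{equation}\label{eqE}
-\Delta u=c_n(Ku^p+E),\qquad E=\sum_\alpha\mathbf 1_{A_\alpha}U_\alpha^p\;c_\alpha\cdot\Phi_\alpha^{-1}.
\end{equation}

\subsubsection{Solving for $(\psi,c)$ in terms of the parameters}

\begin{prop}\label{fixed}
If $\eps_0$ is small, then for every point of $\Omega$ the system \eqref{system} has a solution with $\|(\psi,c)\|=o(1)$, which depends continuously on that point.
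\end{prop}

\begin{proof}
The system reads $\mathcal T(\psi_\alpha,c_\alpha)=\mathcal N_\alpha(\psi,c)$, where
\[
\mathcal N_\alpha(\psi,c)=\chi_\alpha K_\alpha w_\alpha^p-1-p\psi_\alpha-(1-\chi_\alpha)\,c_\alpha\cdot\theta .
\]
Let $\|(\psi,c)\|\le\delta$, with $\delta$ so small that $|\psi_\alpha|\le\frac12$ for all $\alpha$. Where $\chi_\alpha=1$, we have $|w_\alpha-1-\psi_\alpha|\le2\rho_\alpha$ and $\frac12\le w_\alpha\le C$. Thus \eqref{small} gives $\|\mathcal N_\alpha(0,0)\|_{L^q}=o(1)$, and
\[
|\chi_\alpha K_\alpha w_\alpha^{p-1}-1|\le C\big(|\psi_\alpha|+\rho_\alpha+(1-\chi_\alpha)+|K_\alpha-1|\big).
\]
The derivative of $\mathcal N_\alpha$ in a direction $(\psi',c')$ is bounded pointwise by
\[
p\,|\chi_\alpha K_\alpha w_\alpha^{p-1}-1|\,|\psi_\alpha'|+C\rho_\alpha\max_{\alpha'}\|\psi'_{\alpha'}\|_{L^\infty}+(1-\chi_\alpha)|c'_\alpha| .
\]
The $L^q$ norm of this expression is at most $(C\delta+o(1))\|(\psi',c')\|$. Fix $\delta$ small, and then take $\eps_0$ small. The map $(\psi,c)\mapsto(\mathcal T^{-1}\mathcal N_\alpha(\psi,c))_\alpha$ is then a $\frac12$-contraction of the ball of radius $\delta$ into itself, and its fixed point has norm $o(1)$.

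For fixed $(\psi,c)$, each of the finitely many $\mathcal N_\alpha(\psi,c)\in L^q$ depends continuously on the parameters, by bounded convergence. Hence so does the fixed point.
\end{proof}

From now on $u$ is the function given by Proposition \ref{fixed}. For $f\in C^1(\Sn)$ we have
\begin{equation}\label{grad}
|\nabla(U_\alpha\,f\circ\Phi_\alpha^{-1})|\le\frac{C\|f\|_{C^1}U_\alpha}{\mu_\alpha+|y-x_\alpha|}.
\end{equation}
The denominator is at least $|y-P_a|$ if $\alpha=(a,j)$. On $\bar B(P_a,r_0)$ it is at least $C^{-1}|y-P_a|$ for every $\alpha$. Therefore
\begin{equation}\label{rel}
|u-W|\le o(1)W\ \text{ on }\RR^n,\qquad |y-P_a|\,|\nabla(u-W)|\le o(1)W\ \text{ on }\bar B(P_a,r_0).
\end{equation}
In particular $u>0$.

\subsection{Solving the reduced problem}\label{S2}

Define a continuous map $F=(F_\alpha)_\alpha$ on $\Omega$ by
\[
F_\alpha=\frac{(I_{B_\alpha}+J_{B_\alpha})(\mathbf X_{P_a,\mu_\alpha})}{|\Sn|\,\eps\mu_\alpha^2}\quad\text{for }\alpha=(a,j),\qquad
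F_*=\frac{I_{\RR^n}(\mathbf X_{x_*,\mu_*})}{\eps\mu_*}.
\]

\begin{lem}\label{mult}
If $\eps_0$ is small and $F=0$ at a point of $\Omega$, then all $c_\alpha$ vanish there, and $u$ solves \eqref{main}.
\end{lem}

\begin{proof}
By \eqref{poh}, $\int_{B_\alpha}E\,\cD_Xu=0$ for all $\alpha$ and all $X\in\mathfrak X$. Subtracting the identities for the next smaller balls, we get
\begin{equation}\label{annulus}
\int_{A_\alpha\cap B_\alpha}U_\alpha^p\,(c_\alpha\cdot\Phi_\alpha^{-1})\,\cD_Xu=0 .
\end{equation}
Write $\theta=\Phi_\alpha^{-1}(y)$. Then $\cD_{\mu_\alpha e_l}U_\alpha=-m\theta^lU_\alpha$ and $\cD_{y-x_\alpha}U_\alpha=m\theta^{n+1}U_\alpha$. So we can choose $X\in\mathfrak X$ with
\[
\cD_XU_\alpha=(c_\alpha\cdot\theta)U_\alpha,\qquad |X|\le C|c_\alpha|(\mu_\alpha+|y-x_\alpha|),\qquad|\Div X|\le C|c_\alpha| .
\]
Let $d(y)=\min_a|y-P_a|$. By \eqref{grad}, on $A_\alpha\cap B_\alpha$ we have
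\[
\frac{|\cD_X(u-U_\alpha)|}{U_\alpha}\le|c_\alpha|\Big[o(1)+C\rho_\alpha(\theta)\Big(1+\frac{\mu_\alpha}{d(y)}\Big)\Big].
\]
The function $\mu_\alpha/(d\circ\Phi_\alpha)$ is bounded in $L^2(\Sn)$, so the bracket is $o(1)$ in $L^1(\Sn)$ by \eqref{small}. By Lemma \ref{A1}, the complement of $\Phi_\alpha^{-1}(A_\alpha\cap B_\alpha)$ has measure $o(1)$. Hence \eqref{annulus} becomes $\int_{\Sn}(c_\alpha\cdot\theta)^2=o(1)|c_\alpha|^2$, and $c_\alpha=0$.

As a function on the sphere, $u$ is positive and belongs to $W^{2,q}(\Sn)$. By \eqref{eqE} and elliptic regularity it is a classical solution of \eqref{main}.
\end{proof}

Let $\gamma=2^{m+2}|\mathbb S^{n-1}|/|\Sn|$ and
\[
h_{a,j}=\begin{cases}
\big(2/(1+|\xi_{a,j-1}|^2)\big)^m&\text{if }j\ge2,\\[2pt]
\sum_{a'\ne a}(2t_{a',1})^m|\bar P_a-\bar P_{a'}|^{-2m}&\text{if $j=1$, in case (I)},\\[2pt]
U_{x_*,\mu_*}(\bar P_a)&\text{if $j=1$, in case (II)}.
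\end{cases}
\]

\begin{prop}\label{expansion}
We have $F_\alpha=F^0_\alpha+o(1)$, where
\[
F^0_\alpha=\big(H_a\xi_\alpha,\ \gamma\,t_\alpha^{m-2}h_\alpha-b_a(\xi_\alpha)\big)\quad\text{for }\alpha=(a,j),\qquad F^0_*=\nabla\Gamma_k(x_*,\mu_*).
\]
\end{prop}

\begin{proof}
It suffices to prove $F_\alpha-F_\alpha^0\to0$ along a subsequence of an arbitrary sequence of data with $\eps_0\to0$. The heights and the index $\alpha$ may vary along the sequence. We may assume that $a$ is fixed, that the same line of the definition of $h_\alpha$ applies throughout, and that the parameters occurring in $F_\alpha^0$ converge. We denote their limits by the same letters.

Let $\alpha=(a,j)$, $\mu=\mu_\alpha$ and $r=r_\alpha$. By \eqref{hypK}, the assumptions on $K$ in Lemma \ref{A2} hold with $H=H_a$. By \eqref{rel}, \eqref{A1a} and \eqref{A1b}, the function $\mu^mu(P_a+\mu z)$ converges to $U_{\xi_\alpha,1}(z)$ for $z\ne0$, and is at most $C\min\{|z|^{-m},|z|^{-2m}\}$ for $|z|\le r/\mu$. By Lemma \ref{A2}(a), the contribution of $I_{B_\alpha}$ to $F_\alpha$ tends to $(H_a\xi_\alpha,-b_a(\xi_\alpha))$.

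For $J_{B_\alpha}$ we consider $f(z)=\mu^{-m}r^{2m}u(P_a+rz)$ and its gradient on $|z|=1$. By \eqref{rel} we may replace $u$ by $W$. The bubble $U_\alpha$ contributes $2^m|z|^{-2m}$ in the limit. By \eqref{A1a} and \eqref{grad}, the bubbles $(a,l)$ with $l>j$ contribute $O((\mu_{a,j+1}/\mu)^m)\to0$. For the other bubbles there are two cases.

\medskip\noindent\underline{Case 1.} $\alpha$ is upper. Then $\mu^{-m}r^{2m}=\mu_{a,j-1}^m$ and $r/\mu_{a,j-1}\to0$. The preceding bubble, which is $U_{a,j-1}$ or $U_*$, contributes the constant $h_\alpha$ in the limit. The rest contribute $O((\mu_{a,j-1}/r_{a,j-1})^{2m})$ if $j\ge2$, by \eqref{A1a}, and $O(\mu^m)$ if $j=1$. So $f\to2^m|z|^{-2m}+h_\alpha$. By \eqref{scales}, $(\mu/r)^{2m}=t_\alpha^{m-2}\eps\mu^2$.

\medskip\noindent\underline{Case 2.} $\alpha=(a,1)$ is a root. Only the other roots contribute in the limit, and $f\to2^m|z|^{-2m}+h(z)$ with
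\[
h(z)=r_0^{2m}\sum_{a'\ne a}(2t_{a',1}/t_\alpha)^m\,|\bar P_a+r_0z-\bar P_{a'}|^{-2m}.
\]
This function is harmonic near the closed unit ball. By \eqref{scales}, $(\mu/r)^{2m}h(0)/(\eps\mu^2)\to t_\alpha^{m-2}h_\alpha$.

\medskip
In both cases Lemma \ref{A2}(b) shows that the contribution of $J_{B_\alpha}$ to $F_\alpha$ tends to $(0,\gamma t_\alpha^{m-2}h_\alpha)$.

Finally let $\alpha=*$. Then $u\to U_*$ away from the $\bar P_a$, and $\eps^{-1}\nabla K\to\nabla k$. The integrand of $F_*$ is $O(|y-P_a|^{1-n})$ near $P_a$ and $O(|y|^{-2n})$ at infinity, so we may pass to the limit. The limit is $\nabla\Gamma_k(x_*,\mu_*)$, as one sees by differentiating $\Gamma_k(x,\mu)=\int k(x+\mu z)U^{p+1}dz$.
\end{proof}

The equations for the roots are governed by the map
\[
\Theta(\omega)=\big(\gamma\,t_{a,1}^{m-2}h_{a,1}-b_a(0)\big)_{1\le a\le s}\ \text{ in case (I)},\qquad \Theta(\omega)=\nabla\Gamma_k(\omega)\ \text{ in case (II)}.
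\]

\begin{lem}\label{root}
The set $D$ can be chosen so that $\Theta\ne0$ on $\partial D$ and $\deg(\Theta,D,0)\ne0$.
\end{lem}

\begin{proof}
In case (II) take a small ball around the non-degenerate critical point. In case (I) put $\sigma_a=\log t_{a,1}$. The component $\Theta_a$ has the same sign as $\log(\gamma t_{a,1}^{m-2}h_{a,1}/b_a(0))$, which differs by a bounded function from
\[
\Psi_a(\sigma)=(m-2)\sigma_a+m\max_{a'\ne a}\sigma_{a'} .
\]
The map $\Psi$ is continuous on $\RR^s$. It is linear on each cone on which the order of the $\sigma_a$ is fixed, with determinant
\[
\big((m-2)^2-m^2\big)(m-2)^{s-2}<0 .
\]
Thus $|\Psi(\sigma)|\ge C^{-1}|\sigma|$, and the image of $\Psi$ has interior points. Choose a point of the image which is not in the image of the walls of the cones. All its preimages count $-1$, so $\Psi$ has negative degree on large cubes. By linear homotopies the same holds for $\Theta$, and we take for $D$ a large cube in the variables $\sigma$.
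\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Fix $D$ as in Lemma \ref{root}. For upper $\alpha$, the numbers $h_\alpha$ and $b_a(\xi_\alpha)$ lie between two positive constants independent of $T$. Since $m>2$, we can fix $T$ and $c>0$ so that the last component of $F^0_\alpha$ is at least $c$ when $t_\alpha=T$, and at most $-c$ when $t_\alpha=T^{-1}$.

After decreasing $c$, independently of the heights, we have $\max_\alpha|F^0_\alpha|\ge c$ on $\partial\Omega$. This is clear on the faces $t_\alpha=T^{\pm1}$ and $|\xi_\alpha|=\xi_0$. On the face $\omega\in\partial D$, the root components of $F^0$ form a fixed continuous function of the root parameters. This function has no zero there: in case (I) a zero would have all $\xi_{a,1}=0$, so in both cases it would give $\Theta(\omega)=0$.

The same observations show that the linear homotopy from $F^0$ to the product map
\[
\big(\Theta(\omega),\ (H_a\xi_{a,j})_{a,j},\ (t_\alpha-1)_{\alpha\text{ upper}}\big)
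\]
has no zero on $\partial\Omega$. By Proposition \ref{expansion}, for $\eps_0$ small independently of the heights,
\[
\deg(F,\Omega,0)=\deg(F^0,\Omega,0)=\pm\deg(\Theta,D,0)\ne0 .
\]
So $F$ has a zero, and Lemma \ref{mult} gives a solution $u$. Its form follows from \eqref{scales} and \eqref{rel}. By \eqref{small}, its volume is $\sum_\alpha\int_{\Sn}\chi_\alpha w_\alpha^{p+1}=(1+o(1))N|\Sn|$.

Now keep $K$ fixed and let some of the heights tend to infinity. Along a diagonal subsequence all parameters converge. By \eqref{A1a}, the sums $W$ converge locally uniformly on the complement in $\Sn$ of the corresponding points $P_a$. By elliptic estimates, a subsequence of the solutions converges there to a solution with $|u-W|\le\eta W$. On each annulus $\mu_{a,j}\le|y-P_a|\le2\mu_{a,j}$ we have $u^{1/m}\ge C^{-1}\mu_{a,j}^{-1}$. A curve tending to a singular point crosses infinitely many of these annuli, so it has infinite length. Hence the metric is complete.
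\end{proof}

To justify the count given after Theorem \ref{T3}, consider case (I) and put $\vartheta_1=1/(n-4)$ and $\vartheta_j=(1+m\vartheta_{j-1})/(m-2)$. Induction in \eqref{scales} gives $\log\mu_{a,j}=(1+o(1))\vartheta_j\log\eps$, uniformly in $j$. We have $\vartheta_j/\vartheta_{j-1}\ge m/(m-2)$ and $\max_{\bar B(P_a,r_0)}u\asymp\mu_{a,N_a}^{-m}$, while $u$ is small near the points of $\cP(k)$ which carry no tower. Thus $u$ determines all the heights.

\subsection{A priori estimates}\label{S3}

In this subsection $n\ge5$, $k\in\cM$, $k_i\to k$ in $C^2(\Sn)$ and $0<\eps_i\le1$. We assume that $K_i=1+\eps_ik_i$ converges uniformly to a positive function $K_\infty$, and that $u_i$ solves \eqref{main} with $K=K_i$. No bound on the volume is assumed. For large $i$, each critical point $P$ of $k$ is close to exactly one critical point $P_i$ of $k_i$, and $\cP(k_i)=\{P_i:P\in\cP(k)\}$. Constants are now independent of $i$, and $o(\cdot)$ refers to $i\to\infty$.

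\subsubsection{A reflection identity}

Given a ball $B(\zeta,\lambda)$, write
\[
z^\lambda=\zeta+\lambda^2\frac{z-\zeta}{|z-\zeta|^2},\qquad v^\lambda(z)=\Big(\frac\lambda{|z-\zeta|}\Big)^{2m}v(z^\lambda).
\]
For $v,w>0$ put $\mathcal R(w,v)=w^p-v^p-pv^{p-1}(w-v)$. This is non-negative by convexity.

\begin{lem}\label{reflect}
Suppose that, in some stereographic coordinates, $x_i\to P\in\RR^n$, $\mu_i\to0$ and
\begin{equation}\label{vi}
v_i(z):=\kappa^{m/2}\mu_i^mu_i(x_i+\mu_iz)\to U(z)\quad\text{in }C^2_{\rm loc}(\RR^n),\qquad\kappa=K_\infty(P).
\end{equation}
Then $P\in\cP(k)$ and $|x_i-P_i|=o(\mu_i)$. Moreover, with $\zeta=0$, there are $\lambda_i\to1$ such that
\begin{equation}\label{remainder}
\int_{B(0,1/2)}\mathcal R(v_i^{\lambda_i},v_i)\le C\mu_i^2 .
\end{equation}
\end{lem}

\begin{proof}
We have $-\Delta v_i=c_n\tilde K_iv_i^p$, where $\tilde K_i(z)=\kappa^{-1}K_i(x_i+\mu_iz)$ lies between two positive constants and tends to $1$ locally uniformly. Fix $\zeta\in\RR^n$, and put $\bar\lambda=\sqrt{1+|\zeta|^2}$ and
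\[
Z_\zeta(z)=U(z)\,\frac{1+2\zeta\cdot z-|z|^2}{1+|z|^2}.
\]
The quotient $Z_\zeta/U$ is a first spherical harmonic, so $-\Delta Z_\zeta=c_npU^{p-1}Z_\zeta$. Also $Z_\zeta$ is positive in $B(\zeta,\bar\lambda)$ and vanishes on its boundary.

\medskip\noindent\underline{Step 1.} Choice of the sphere. The first Dirichlet eigenvalue of $-\Delta-c_npU^{p-1}$ on $B(\zeta,\lambda)$ is strictly decreasing in $\lambda$ and vanishes at $\bar\lambda$. Consider the first Dirichlet eigenvalue of
\[
L_{i,\lambda}=-\Delta-c_np\,\tilde K_i(z^\lambda)\,v_i^{p-1}\quad\text{on }B(\zeta,\lambda).
\]
It is continuous in $\lambda$. For each $\lambda$ it converges to the former eigenvalue, because the potentials converge boundedly almost everywhere. So it vanishes at some $\lambda_i\to\bar\lambda$. Let $\varphi_i>0$ be the corresponding eigenfunction, normalized to have the same maximum as $Z_\zeta$ and extended by zero. By $W^{2,q}$ estimates and the simplicity of the first eigenvalue, $\varphi_i\to\max\{Z_\zeta,0\}$ uniformly.

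\medskip\noindent\underline{Step 2.} The identity. Write $\lambda=\lambda_i$ and $B=B(\zeta,\lambda_i)$. Since $u_i$ is a solution on the whole sphere, $v_i^\lambda$ extends to a $C^2$ function on $\bar B$, and $-\Delta v_i^\lambda=c_n\tilde K_i(z^\lambda)(v_i^\lambda)^p$. Hence
\[
c_n^{-1}L_{i,\lambda}(v_i^\lambda-v_i)=\tilde K_i(z^\lambda)\,\mathcal R(v_i^\lambda,v_i)-\big(\tilde K_i(z)-\tilde K_i(z^\lambda)\big)v_i^p .
\]
Both $v_i^\lambda-v_i$ and $\varphi_i$ vanish on $\partial B$. Multiplying by $\varphi_i$ and integrating, we obtain
\begin{equation}\label{identity}
0\le\int_B\tilde K_i(z^\lambda)\,\mathcal R(v_i^\lambda,v_i)\,\varphi_i=\int_B\big(\tilde K_i(z)-\tilde K_i(z^\lambda)\big)v_i^p\varphi_i .
\end{equation}

\medskip\noindent\underline{Step 3.} Expansion of the right side. Let $g_i=\nabla k_i(x_i)$ and $H=\nabla^2k(P)$. The Hessians of the $k_i$ are uniformly bounded on $\RR^n$, so
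\[
k_i(x_i+\mu_iz)=k_i(x_i)+\mu_i\,g_i\cdot z+\mu_i^2Q_i(z),
\]
where $|Q_i(z)|\le C|z|^2$ on $\RR^n$ and $Q_i(z)\to\frac12z\cdot Hz$ locally uniformly. On $B$ we have $|z^\lambda|\le C|z-\zeta|^{-1}$, so dominated convergence applies to the linear and to the quadratic term.

The inversion in $\partial B(\zeta,\bar\lambda)$ corresponds to the reflection of $\Sn$ in the equator $\{Z_\zeta=0\}$. It therefore reverses the sign of the measure $U^pZ_\zeta\,dz$. Thus, for $f$ of at most quadratic growth,
\[
\int_{B(\zeta,\bar\lambda)}\big(f(z)-f(z^{\bar\lambda})\big)U^pZ_\zeta=\int_{\RR^n}f\,U^pZ_\zeta .
\]
By symmetry, the right side equals $C_1\zeta$ for $f=z$, and $-C_2\tr H$ for $f=\frac12z\cdot Hz$, with constants depending only on $n$. Clearly $C_1>0$. Taking $\zeta=0$ and $f=|z|^2$ on the left side shows that $C_2>0$. So the right side of \eqref{identity} equals
\begin{equation}\label{rhs}
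\frac{\eps_i}\kappa\Big[C_1\mu_i\,g_i\cdot\zeta-C_2\mu_i^2\tr H+o(\mu_i|g_i|)+o(\mu_i^2)\Big].
\end{equation}

This is non-negative for each fixed $\zeta$. The choices $\zeta=\pm e_l$ give $|g_i|\le C\mu_i$, so $P$ is a critical point of $k$. Any limit point $g$ of $g_i/\mu_i$ satisfies $C_1g\cdot\zeta\ge C_2\tr H$ for all $\zeta\in\RR^n$. Hence $g=0$ and $\tr H\le0$. Since $k\in\cM$, we get $P\in\cP(k)$ and $|x_i-P_i|\le C|g_i|=o(\mu_i)$. Finally, \eqref{identity} and \eqref{rhs} with $\zeta=0$ give \eqref{remainder}.
\end{proof}

\begin{prop}\label{upper}
For large $i$ we have $u_i\le C\operatorname{dist}(\cdot,\cP(k_i))^{-m}$ on $\Sn$.
\end{prop}

\begin{proof}
Let $d_i=\operatorname{dist}(\cdot,\cP(k_i))$. Suppose that the maximum of $d_i^mu_i$, attained at $x_i$, tends to infinity along a subsequence. We may assume that $x_i\to P$, and we use coordinates in which $P$ is finite. Define $v_i$ as in \eqref{vi}, with $\mu_i$ determined by $v_i(0)=2^m$. Then $\mu_i/d_i(x_i)\to0$, and so $v_i\le2^m+o(1)$ on compact sets. By elliptic estimates and \cite{CGS}, a subsequence of $v_i$ converges to $U$. Lemma \ref{reflect} now gives $d_i(x_i)=o(\mu_i)$, a contradiction.
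\end{proof}

\subsubsection{Dimensions five and six}

\begin{prop}\label{low}
Let $n\in\{5,6\}$, $K\in\cM\cap C^2_+$ and $K_i\to K$ in $C^2$. Suppose that there are solutions $u_i$ for $K_i$ with $\max u_i\to\infty$. Then $n=6$, and there are a solution $u_\infty$ of \eqref{main} and a point $P\in\cP(K)$ such that
\begin{equation}\label{resonance}
60\,K(P)^2u_\infty(P)+\Delta_{g_0}K(P)=0 .
\end{equation}
\end{prop}

\begin{proof}
We apply the preceding results with $\eps_i=1$ and $k_i=K_i-1$. We use coordinates in which all critical points of $K$ are finite, fix a small $r_0>0$, and pass to subsequences freely. We may assume that $\max_{\bar B(P,r_0)}u_i\to\infty$ for $P$ in a non-empty set $\Sigma\subset\cP(K)$, and, by Proposition \ref{upper}, that $u_i$ is locally bounded on $\Sn\setminus\Sigma$.

\medskip\noindent\underline{Step 1.} A first bound near $P\in\Sigma$. Let $x_i$ be a maximum point of $u_i$ in $\bar B(P,r_0)$. Then $x_i\to P$ by Proposition \ref{upper}. Define $\mu_i=\mu_{P,i}$ by $v_i(0)=2^m$. As before \eqref{vi} holds, so $|x_i-P_i|=o(\mu_i)$ and \eqref{remainder} is available.

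Let $4\mu_i\le r\le r_0$. By Proposition \ref{upper} and the Harnack inequality, all values of $u_i$ on the annulus $r\le|y-x_i|\le2r$ are comparable to their maximum $M$. This annulus is the image, under $z\mapsto x_i+\mu_iz^{\lambda_i}$, of a subset of $B(0,\frac12)$ of volume comparable to $(\mu_i/r)^n$. On that subset $v_i\le C$ and $v_i^{\lambda_i}\asymp r^{2m}\mu_i^{-m}M$. Since $p\ge2$, we have $\mathcal R(w,v)\ge(w-v)_+^p$. So \eqref{remainder} gives
\[
r^{2m}\mu_i^{-m}M\le C+C(\mu_i^{2-n}r^n)^{1/p}.
\]
Using $mp=m+2$, and $u_i\le u_i(x_i)$ on $B(x_i,4\mu_i)$, we conclude that
\begin{equation}\label{first}
u_i\le C\big(U_{P_i,\mu_i}+\mu_i^{(2-m)/p}|y-P_i|^{-2/p}\big)\quad\text{on }B(P_i,r_0).
\end{equation}

\medskip\noindent\underline{Step 2.} Iteration. In this step all functions are regarded on $\Sn$. Let $W_i$ correspond to $\sum_{P\in\Sigma}U_{P_i,\mu_{P,i}}$, and let $d_i$ be the distance to $\{P_i:P\in\Sigma\}$. Put $\bar\mu_i=\max_{P\in\Sigma}\mu_{P,i}$ and $\tau_i=\bar\mu_i^{(2-m)/p}$. Note that $W_i\ge C^{-1}\bar\mu_i^m$. By \eqref{first} and the Harnack inequality away from $\Sigma$,
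\[
u_i\le C(W_i+\tau_id_i^{-2/p})\quad\text{on }\Sn .
\]
The kernel of $\cL^{-1}$ is positive and comparable to $\operatorname{dist}^{2-n}$. Hence
\[
\cL^{-1}(W_i^p)\le CW_i,\qquad\cL^{-1}(d_i^{-2})\le C(1+|\log d_i|)\le Cd_i^{-1/p},\qquad\cL^{-1}(d_i^{-1})\le C .
\]
Inserting the bound for $u_i$ repeatedly into $u_i=\cL^{-1}(K_iu_i^p)$, we get
\begin{equation}\label{second}
u_i\le C_l\big(W_i+\tau_i^{p^l}\big)\quad\text{for each fixed }l\ge2 .
\end{equation}

\medskip\noindent\underline{Step 3.} The case $n=5$. Here $m<2$, so \eqref{second} with $l$ large gives $u_i\le CW_i$. Choose $P\in\Sigma$ with $\mu_i=\mu_{P,i}=\bar\mu_i$, and let $B=B(P_i,r_0)$. Then $u_i\le CU_{P_i,\mu_i}$ on $B(P_i,2r_0)$. So $u_i+|\nabla u_i|\le C\mu_i^{3/2}$ on $\partial B$, and $J_B(y-P_i)=O(\mu_i^3)$. By Lemma \ref{A2}(a) with $\xi=0$, the quotient $I_B(y-P_i)/\mu_i^2$ has a non-zero limit. This contradicts \eqref{poh}.

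\medskip\noindent\underline{Step 4.} The case $n=6$. Here $m=p=2$, and \eqref{second} reads $u_i\le C(W_i+1)$ on the sphere. Thus $u_i$ converges in $C^2_{\rm loc}(\mathbb S^6\setminus\Sigma)$ to a bounded function $u_\infty\ge0$, which solves $\cL u_\infty=Ku_\infty^2$ on all of $\mathbb S^6$. Fix $P\in\Sigma$, put $\kappa=K(P)$, and return to $\RR^6$. We claim that
\begin{equation}\label{neck6}
u_i(P_i+\sqrt{\mu_i}\,z)\to4\kappa^{-1}|z|^{-4}+u_\infty(P)\quad\text{in }C^1_{\rm loc}(\RR^6\setminus\{0\}).
\end{equation}

Green's formula reads $u_i(y)=c\int|y-y'|^{-4}K_iu_i^2\,dy'$, where $c\int U^2=4$. Take $y=P_i+\sqrt{\mu_i}z$ and a large number $R$, and split the integral into three parts.
\begin{itemize}
\item By \eqref{vi}, the part $|y'-P_i|\le R\mu_i$ tends to $c\kappa^{-1}|z|^{-4}\int_{B(0,R)}U^2$.
\item On $R\mu_i\le|y'-P_i|\le R^{-1}$ we have $u_i^2\le C(\mu_i^4|y'-P_i|^{-8}+1)$, so this part is $O(R^{-2})$.
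\item The remaining part tends to $c\int_{|y'-P|\ge1/R}|P-y'|^{-4}Ku_\infty^2$, because $\int U_{x,\mu}^2=O(\mu^2)$ for the bubbles at the other points of $\Sigma$.
\end{itemize}
Letting $R\to\infty$ gives pointwise convergence in \eqref{neck6}. The functions on the left and their Laplacians are locally bounded, so the claim follows.

We now apply \eqref{poh} on $B(P_i,\sqrt{\mu_i})$, where $u_i\le CU_{P_i,\mu_i}$. Both parts of Lemma \ref{A2} apply, with $A=\kappa^{-1}$, $\xi=0$, $t=1$ and $h\equiv u_\infty(P)$. Since $\gamma=16|\mathbb S^5|/|\mathbb S^6|=15$, we obtain
\[
\tfrac14\kappa^{-3}\Delta K(P)+15\,\kappa^{-1}u_\infty(P)=0 .
\]
The Euclidean quantities $\Delta K(P)$ and $u_\infty(P)$ are both $U(P)$ times their spherical counterparts. This proves \eqref{resonance}. As $\Delta_{g_0}K(P)<0$, we have $u_\infty(P)>0$, and $u_\infty$ is positive by the strong maximum principle.
\end{proof}

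\subsection{Proofs of Theorems \ref{T1} and \ref{T2}}

\begin{proof}[Proof of Theorem \ref{T1}]
(a) Let $\mathcal G$ consist of those $K\in\cM\cap C^2_+$ for which every solution $u$ has the following properties: the operator $\cL-pKu^{p-1}$ is injective, and, if $n=6$, $u$ does not satisfy \eqref{resonance} at any point of $\cP(K)$.

Let $K\in\mathcal G$ and $K_i\to K$ in $C^2$. By Proposition \ref{low}, any solutions $u_i$ for $K_i$ are uniformly bounded. At a maximum point of $u_i$ we have $K_iu_i^{p-1}\ge1$. By the Harnack inequality and elliptic estimates, a subsequence of $u_i$ therefore converges in $C^2$ to a solution for $K$. The failure of either property passes to such limits. It follows that $\mathcal G$ is open and that $\Lambda$ is locally bounded on it. For $K\in\mathcal G$ the solutions are isolated and form a compact set, so they are finite in number.

For density it suffices to approximate a smooth $K_0\in\cM\cap C^2_+$ in $C^\ell$, for each finite $\ell\ge2$. Take an integer $r>\ell+n/2$. Let $\mathcal H$ be the space of $f\in H^r(\Sn)$ which vanish, with their first and second derivatives, at the critical points of $K_0$. For small $f\in\mathcal H$, the function $K_0+f$ is positive and has the same critical points as $K_0$, with the same values and Hessians. For such $f$ and positive $u\in W^{2,q}(\Sn)$, consider the smooth maps
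\begin{align*}
G(u,f)&=\cL u-(K_0+f)u^p\in L^q,\\
G_P(u,f)&=\big(G(u,f),\ 60K_0(P)^2u(P)+\Delta_{g_0}K_0(P)\big)\in L^q\times\RR,\qquad P\in\cP(K_0).
\end{align*}
Their derivatives in $u$ are Fredholm, of index $0$ and $-1$ respectively. So their full derivatives have closed range. If $(\phi,\tau)\in(L^q)^*\times\RR$ annihilates the range of the derivative of $G_P$, then $\int\phi fu^p=0$ for all $f\in\mathcal H$. Hence $\phi=0$, and then $\tau=0$. Thus $0$ is a regular value of $G_P$, and likewise of $G$.

By the Sard--Smale theorem there are arbitrarily small $f$ for which $0$ is a regular value of $G(\cdot,f)$ and of all $G_P(\cdot,f)$. The latter maps have negative index, so they have no zeros. Therefore $K_0+f\in\mathcal G$. Since $\mathcal G$ is open, it also contains smooth approximations of $K_0+f$.

(b) Let $\mathcal U$ be the interior in $C^2_+$ of the set of $K$ which admit solutions of arbitrarily large volume. It is invariant under multiplication by positive constants. Let $K_0\in C^2_+$, normalized so that $\max K_0=K_0(O)=1$. Let $\chi:\RR\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
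\[
K_\delta=K_0+\chi\big(\operatorname{dist}(\cdot,O)/\delta\big)(1-K_0).
\]
Then $K_\delta-K_0$ is $O(\delta)$ in $C^1$ and $O(1)$ in $C^2$, so it tends to zero in $C^{1,\beta}$ as $\delta\to0$. Also $0<K_\delta\le1$, and $K_\delta=1$ on the ball $V$ of radius $\delta$ about $O$.

Choose a smooth $k$ with two non-degenerate local maxima in $V$. For each small $\eps>0$, every $K$ sufficiently close to $K_\delta+\eps k$ in $C^2$ is positive and satisfies \eqref{hypK}. By case (I) of Theorem \ref{T3}, $K_\delta+\eps k\in\mathcal U$. Letting $\eps\to0$ and then $\delta\to0$ proves the density of $\mathcal U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Part (a) follows from Theorem \ref{T3} with $V=\Sn$, since $\cP(k)\ne\emptyset$.

Suppose that (b) fails. Then we are in the setting of Subsection \ref{S3}, with $\eps_i\to0$ and $\cP(k)=\{P\}$. We use coordinates centered at $P$, and after small translations we may assume that $P_i=0$. By \eqref{poh},
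\begin{equation}\label{KW}
\int_{\RR^n}(X\cdot\nabla k_i)\,u_i^{p+1}=0\qquad\text{for all }X\in\mathfrak X .
\end{equation}
By Proposition \ref{upper}, a subsequence of $u_i$ converges in $C^2_{\rm loc}(\Sn\setminus\{P\})$ to a solution $u_\infty\ge0$ of $\cL u_\infty=u_\infty^p$. Projecting from $P$ and applying \cite{CGS}, we see that $u_\infty$ is a bubble or zero.

\medskip\noindent\underline{Case 1.} $u_\infty=U_{x,\mu}$. The integrand in \eqref{KW} is $O(|y|^{1-n})$ near the origin and $O(|y|^{-2n})$ at infinity. Passing to the limit gives $\nabla\Gamma_k(x,\mu)=0$, contrary to the hypothesis.

\medskip\noindent\underline{Case 2.} $u_\infty=0$. The function $\phi=|y|^{-3m/2}$ satisfies $-\Delta\phi=\frac34m^2|y|^{-2}\phi$, and $u_i/\phi$ tends to zero at the origin and at infinity. At a local maximum of $u_i/\phi$ we have $c_nK_iu_i^{p-1}\ge\frac34m^2|y|^{-2}$. Hence $|y|^mu_i>\delta$ at such a point, for some $\delta=\delta(n)>0$.

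So the compact set $\{|y|^mu_i\ge\delta\}$ is non-empty. Let $\mu_i$ be the maximum of $|y|$ on it. Then $\mu_i\to0$ because $u_\infty=0$, and $u_i/\phi$ has no local maximum in $|y|>\mu_i$. Together with Proposition \ref{upper}, this shows that $v_i(z)=\mu_i^mu_i(\mu_iz)$ satisfies
\[
\max_{|z|=1}v_i=\delta,\qquad v_i(z)\le C\min\{|z|^{-m},|z|^{-3m/2}\}.
\]
A subsequence converges on $\RR^n\setminus\{0\}$ to a non-zero solution $v$ of $-\Delta v=c_nv^p$. Its Kelvin transform is $O(|z|^{-m/2})$ at the origin. It therefore solves, across the origin, a linear equation with potential $O(|z|^{-1})$, and the singularity is removable. By \cite{CGS} the Kelvin transform is a bubble, and so $v=U_{\xi,t}$ for some $\xi$ and $t>0$.

Let $H=\nabla^2k(P)$. By \eqref{KW} and Lemma \ref{A2}(a),
\[
H\xi=0,\qquad \xi\cdot H\xi+\frac{t^2\tr H}{n-2}=0 .
\]
This forces $\tr H=0$, a contradiction. Part (b) is proved.

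\medskip
For the last assertion, note that the $n+1$ derivatives of $U_{x,\mu}^{p+1}$ with respect to $(x,\mu)$ are linearly independent. So for each $(x,\mu)$ the linear map $k\mapsto\nabla\Gamma_k(x,\mu)$ from $C^2(\Sn)$ to $\RR^{n+1}$ is onto. By the Sard--Smale theorem, $\Gamma_k$ is a Morse function for a dense set of $k\in\cM$. Each such $k$ satisfies the hypothesis of (a) or of (b), and the conclusion then holds for all $k'$ in a neighborhood of $k$. The union of these neighborhoods is open and dense.
\end{proof}

\appendix

\section{Appendix: Technical estimates}

\subsection{Interaction of the bubbles in a tower}

We use the notation and conventions of Subsection \ref{S1}.

\begin{lem}\label{A1}
For $\alpha=(a,j)$ and $r=|y-P_a|$ we have
\begin{equation}\label{A1a}
\begin{aligned}
\sum_{l\ge j}U_{a,l}&\le C\min\{r^{-m},\mu_\alpha^mr^{-2m}\}&&\text{for }r>0,\\
W-\sum_{l\ge j}U_{a,l}&\le C\mu_\alpha^mr_\alpha^{-2m}&&\text{for }r\le r_0 .
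\end{aligned}
\end{equation}
Moreover, for every $\alpha$, \eqref{small} holds and $\Sn\setminus\Phi_\alpha^{-1}(A_\alpha\cap B_\alpha)$ has measure $o(1)$.
\end{lem}

\begin{proof}
Since $|\xi_{a,l}|\le1$, we have $U_{a,l}\asymp\mu_{a,l}^m(\mu_{a,l}^2+r^2)^{-m}$. Hence
\[
r^mU_{a,l}\le C\min\{r/\mu_{a,l},\ \mu_{a,l}/r\}^m .
\]
As $\mu_{a,l+1}\le\frac12\mu_{a,l}$, summation gives the first line of \eqref{A1a}.

For the second line, the bubbles $(a,l)$ with $l<j$ contribute at most $C\mu_{a,j-1}^{-m}$, the other towers at most $C\mu_{a,1}^m$, and $U_*$ at most $C$. If $\alpha$ is upper, then $\mu_\alpha^mr_\alpha^{-2m}=\mu_{a,j-1}^{-m}\ge1$. If $\alpha$ is a root, only the other towers occur, and $\mu_\alpha^mr_\alpha^{-2m}\ge\mu_{a,1}^m$. This proves \eqref{A1a}.

It follows that, for $r\le r_0$,
\begin{equation}\label{A1b}
\frac{W-U_\alpha}{U_\alpha}\le C\Big(\frac{\mu_\alpha^2+r^2}{r_\alpha^2}\Big)^m+C\Big(\frac{\mu_{a,j+1}}{\mu_\alpha}\Big)^m\Big(1+\frac{\mu_\alpha^2}{r^2}\Big)^m,
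\end{equation}
where the last term is absent if $j=N_a$. The right side is bounded on $A_\alpha\cap B_\alpha$, because $r_{a,j+1}^2=\mu_{a,j+1}\mu_\alpha$. In case (I), on the exterior region, both $W$ and $U_{1,1}$ are comparable to $\mu_{1,1}^m(1+|y|)^{-2m}$. Hence $\rho_\alpha\le C$.

Fix a large $R$. For small $\eps_0$, the annulus $R^{-1}\mu_\alpha\le r\le R\mu_\alpha$ lies in $A_\alpha\cap B_\alpha$. On it the right side of \eqref{A1b} is $o(1)$, and $|K-1|\le C\eps$. The complement of its preimage under $\Phi_\alpha$ has measure at most $CR^{-n}$. The functions in \eqref{small} are uniformly bounded, so the remaining assertions follow for $\alpha=(a,j)$.

For $\alpha=*$, the first line of \eqref{A1a} gives
\[
\frac{W-U_*}{U_*}\le C(1+|y|)^{2m}\sum_a\mu_{a,1}^m|y-P_a|^{-2m}.
\]
This is bounded on $A_*$, where $|y-P_a|^2\ge\mu_{a,1}$, and it is $o(1)$ outside any fixed neighborhood of the $\bar P_a$. Since $|K-1|\le C\eps$ everywhere in case (II), we conclude as before.
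\end{proof}

\subsection{Asymptotics of the Pohozaev integrals}

\begin{lem}\label{A2}
Let $n\ge5$. Let $P_i\in\RR^n$, $\eps_i,\mu_i>0$ and $r_i\in(0,\infty]$, with $r_i/\mu_i\to\infty$. Put $B_i=B(P_i,r_i)$ and $\mathbf X_i=\mathbf X_{P_i,\mu_i}$. Suppose that $|K_i|\le C$ and $|\nabla K_i(y)|\le C\eps_i|y-P_i|$ on $B_i$, and that $(\eps_i\mu_i)^{-1}\nabla K_i(P_i+\mu_iz)\to Hz$ for all $z$. Form $I_{B_i}$ and $J_{B_i}$ with $K_i$ and positive $C^1$ functions $u_i$, and let $A>0$.
\begin{enumerate}[(a)]
\item Suppose that $\mu_i^mu_i(P_i+\mu_iz)$ converges to $A\,U_{\xi,t}(z)$ for $z\ne0$, and is bounded by $C\min\{|z|^{-m},|z|^{-3m/2}\}$ for $|z|<r_i/\mu_i$. Then
\[
\frac{I_{B_i}(\mathbf X_i)}{|\Sn|\,\eps_i\mu_i^2}\to A^{p+1}\Big(H\xi,\ \xi\cdot H\xi+\frac{t^2\tr H}{n-2}\Big).
\]
\item Suppose that $r_i<\infty$ and that $\mu_i^{-m}r_i^{2m}u_i(P_i+r_iz)$ converges to $f(z)=2^mA|z|^{-2m}+h(z)$, together with its gradient, uniformly on $|z|=1$. If $h$ is harmonic near the closed unit ball, then
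\[
\frac{J_{B_i}(\mathbf X_i)}{|\Sn|\,(\mu_i/r_i)^{2m}}\to\big(0,\ \gamma Ah(0)\big),\qquad\gamma=\frac{2^{m+2}|\mathbb S^{n-1}|}{|\Sn|}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Substitute $y=P_i+\mu_iz$. The integrand of $I_{B_i}(\mathbf X_i)/(\eps_i\mu_i^2)$ converges to $A^{p+1}(Hz,\,z\cdot Hz)\,U_{\xi,t}^{p+1}$. It is bounded by $C|z|(1+|z|)\min\{|z|^{-n},|z|^{-3n/2}\}$, which is integrable since $n>4$. The result follows from
\[
\int U^{p+1}=|\Sn|,\qquad\int z\,U^{p+1}=0,\qquad\int z_lz_{l'}\,U^{p+1}=\frac{|\Sn|}{n-2}\,\delta_{ll'} .
\]

(b) Substitute $y=P_i+r_iz$. The terms containing $K_i$ are $O((\mu_i/r_i)^n)$, and the first $n$ components of $J_{B_i}(\mathbf X_i)$ are $O((\mu_i/r_i)^{2m+1})$. The last component, divided by $(\mu_i/r_i)^{2m}$, converges to the value at $\varrho=1$ of
\[
\frac1{m^2}\int_{|z|=\varrho}\Big(\varrho|\nabla f|^2-2\,\partial_\nu f\,(z\cdot\nabla f+mf)\Big).
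\]
Since $f$ is harmonic in the punctured ball, the computation leading to \eqref{poh} shows that this integral does not depend on $\varrho\in(0,1]$. As $\varrho\to0$, the terms of order $\varrho^{-4m-1}$ in the integrand cancel, and what remains is $4m^2\,2^mAh(0)\varrho^{1-n}+O(\varrho^{2-n})$. So the limit is $2^{m+2}|\mathbb S^{n-1}|Ah(0)$.
\end{proof}

\end{document}
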